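\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\tP}{\tilde\Phi}
\newcommand{\cC}{\mathcal C}
\newcommand{\pen}{\operatorname{pen}}

\begin{document}

\title{False Discovery Rate Thresholding\\ over the Whole Sparse Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sparse vector is observed in Gaussian noise and estimated by hard thresholding at the
Benjamini--Hochberg level. Abramovich, Benjamini, Donoho and Johnstone determined the worst-case
risk of this rule for white noise, $\ell_r$ losses with $r\le2$, and sparsity between $\log^5n$
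and $n^{1-\delta}$. We give a necessary and sufficient condition for its asymptotic minimaxity.
The condition covers every nearly black, strong $\ell_p$ or weak $\ell_p$ ball whose normalized
radius tends to zero, every loss with $p<r<\infty$, every sequence of false discovery levels $q_n$,
and correlated noise with any prescribed bound on the spectral norm.

The criterion follows from a uniform expansion of the whole risk function. For squared error and
nearly black vectors we also expand the excess over the minimax risk. The level $q=1/2$ is never
second-order minimax, while smaller levels are, provided the signal is not extremely sparse.

Finally, we prove the conjecture of those authors on the penalty $2k\log(n/k)$ for all $\ell_r$
losses. This penalty turns out to be second-order minimax at every sparsity $1\le s=o(n)$ at once.
No single sequence of false discovery levels covers that range, even to first order.
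\end{abstract}

\section{Introduction}

A threshold for estimating a sparse signal should be high when few coordinates are nonzero and
lower when many are. The testing procedure of \citet{BH} sets its cutoff in just this way, and
\citet{AB} proposed using it for estimation. The theorem of \citet{ABDJ}, hereafter ABDJ, shows
that the resulting estimator attains the minimax risk, constant included, when the false discovery
rate (FDR) is held at or below one half.

That theorem excludes very sparse and mildly sparse signals, and it requires independent noise.
It also says nothing about how to choose among the levels below one half. This paper addresses
these three points.

\subsection{Thresholding and Sparsity}

We observe
\[
 y=\mu+z,\qquad z\sim N_n(0,\Sigma),\qquad \Sigma\in\cC(\lambda).
\]
Here $\cC(\lambda)$ is the set of correlation matrices with largest eigenvalue at most
$\lambda=\lambda_n\in[1,n]$. Thus $\lambda=1$ is white noise, and $\lambda=n$ allows any
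correlation. Fix $0\le p<r<\infty$. The mean lies in one of the sets
\[
 \Theta_n=\{\|\mu\|_0\le s\},\qquad
 \Theta_n=\Big\{\sum_i|\mu_i|^p\le s\Big\},\qquad
 \Theta_n=\{|\mu|_{(l)}^p\le s/l\ \text{ for all }l\},
\]
where $|\mu|_{(1)}\ge|\mu|_{(2)}\ge\cdots$. These are the nearly black ball $\ell_0$ (with $p=0$
and $s$ a positive integer), the strong ball $\ell_p$ and the weak ball $m_p$ (with $p>0$ and
$s>0$). In the notation of ABDJ, $s=n\eta_n$ or $s=n\eta_n^p$. Our only assumption on $s=s_n$ is
\[
 s/n\to0 .
\]
Write $\rho(\hat\mu;\mu,\Sigma)=E\|\hat\mu-\mu\|_r^r$ for the risk. Let $\bar\rho(\hat\mu)$ be its
supremum over $\Theta_n\times\cC(\lambda)$, and let $R_n=\inf_{\hat\mu}\bar\rho(\hat\mu)$.

Let $\tP=1-\Phi$ be the Gaussian tail. For a level $q=q_n\in(0,1)$, define $t[\nu]$ by
$2\tP(t[\nu])=q\nu/n$, with $t[0]=\infty$ and $t[\nu]=0$ for $\nu\ge n/q$. The FDR estimator is
\[
 \hat\mu_{F,i}=y_i\,I\{|y_i|\ge t[\hat k]\},\qquad
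 \hat k=\max\{l\le n:\ |y|_{(l)}\ge t[l]\},
\]
with $\hat k=0$ if there is no such $l$. It retains a set $S$ of exactly $\hat k$ coordinates.

\subsection{Earlier Work}

Theorem 1.1 of ABDJ assumes $\lambda=1$, $r\le2$, $\log^5n\le s\le n^{1-\delta}$, and
$q_n\ge c/\log n$ with a limit $q<1$. It states that
\begin{equation}\label{eq:abdj}
 \frac{\bar\rho(\hat\mu_F)}{R_n}\to1+\gamma_{rp}\frac{(2q-1)_+}{1-q},
\end{equation}
where $\gamma_{rp}=1-p/r$ for weak balls and $\gamma_{rp}=1$ otherwise. ABDJ conjectured
minimaxity for the penalty $2k\log(n/k)$ as well, and named dependent noise as a next step.

\citet{WZ} proved the conjecture for squared error, lowering the exponent $5$ to any number above
$4.5$. \citet{JZ} reached the range $1\le s=o(n)$, and very small $\ell_p$ balls, for squared
error in white noise. They did so by replacing hard thresholding with soft or other Lipschitz
rules, and their theorems exclude $\hat\mu_F$. \citet{SC} obtained the sharp squared-error
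constant on $\ell_0$ balls for SLOPE, another continuous rule. \citet{VS} studied the mean-square
risk of FDR thresholding under weak dependence.

The second-order term of the sparse minimax risk goes back to \citet{J94b}. \citet{GWM} and
\citet{Han} study estimators that attain it when tuned with knowledge of $s$. We know of no earlier
second-order result for a rule that adapts to $s$.

\subsection{Main Results}

Define two thresholds and a size function by
\[
 \tau^2=2\log\frac{n}{s\vee1},\qquad t^2=\tau^2+2\log\frac1q,\qquad
 H(u)=\sup_{\mu\in\Theta_n}\sum_i(|\mu_i|\wedge u)^r .
\]
An explicit formula for $H$ is given in \eqref{eq:H}. We shall see that $R_n\sim H(\tau)$ for
every choice of $\lambda$.

\begin{theorem}\label{th:iff}
Let $0\le p<r<\infty$ and $s/n\to0$. Let $q_n\in(0,1)$ and $\lambda_n\in[1,n]$ be arbitrary. Then
$\bar\rho(\hat\mu_F)\sim R_n$ if and only if
\[
 \text{\rm(a)}\ \ \limsup q_n\le\tfrac12,\qquad
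 \text{\rm(b)}\ \ H(t)\sim H(\tau),\qquad
 \text{\rm(c)}\ \ q_n\lambda_nt^r=o(H(\tau)).
\]
\end{theorem}

Since $H(\tau)\le H(t)\le(t/\tau)^rH(\tau)$, condition (b) holds whenever $t\sim\tau$. By
\eqref{eq:H}, the converse is true if $p=0$ or $s/\tau^p\to\infty$. In those cases the criterion
reads
\begin{equation}\label{eq:simple}
 \limsup q_n\le\tfrac12,\qquad \log(1/q_n)=o(\log(n/s)),\qquad q_n\lambda_n=o(s/\tau^p).
\end{equation}

Behind the criterion is a formula for the risk at each $\mu$. Put
\[
 w_i=\Big(1\wedge\frac{|\mu_i|}t\Big)^r,\qquad h(\mu)=\sum_iw_i,\qquad
 d(\mu)=\sum_iw_i\Phi(|\mu_i|-t),\qquad \kappa=\frac{H(t)}{t^r}.
\]
Here $h(\mu)$ is an effective number of signals, $d(\mu)$ approximates the expected number
detected, and $\kappa=\sup_{\Theta_n}h$.

\begin{theorem}\label{th:risk}
Suppose that $\limsup q_n<1$, and that either $\lambda=1$ or $q\lambda=o(\kappa)$. Then, uniformly
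over $\Sigma\in\cC(\lambda)$ and all $\mu$ with $h(\mu)\le\kappa$,
\[
 \rho(\hat\mu_F;\mu,\Sigma)=t^r\Big\{h(\mu)+\frac{2q-1}{1-q}\,d(\mu)+\frac q{(1-q)^2}
 +o(\kappa+q)\Big\}.
\]
\end{theorem}

\begin{corollary}\label{cor:const}
Suppose that $\limsup q_n<1$.

\noindent{\rm(i)} If $s/t^p\to\infty$ and $q\lambda=o(s/t^p)$, then
\[
 \frac{\bar\rho(\hat\mu_F)}{R_n}\sim\Big(\frac t\tau\Big)^{r-p}
 \Big\{1+\gamma_{rp}\frac{(2q-1)_+}{1-q}\Big\}.
\]
{\rm(ii)} If $p=0$ and $\lambda=1$, then throughout $1\le s=o(n)$,
\[
 \frac{\bar\rho(\hat\mu_F)}{R_n}\sim\Big(\frac t\tau\Big)^{r}
 \Big\{1+\frac{(2q-1)_+}{1-q}+\frac q{s(1-q)^2}\Big\}.
\]
\end{corollary}

Part (i) contains \eqref{eq:abdj}. The next theorem distinguishes among the levels $q\le1/2$.

\begin{theorem}\label{th:second}
Let $p=0$, $r=2$, $\lambda=1$ and $1\le s=o(n)$. Then
$R_n=s\tau^2-(2+o(1))s\tau\sqrt{2\log\tau}$. If $\tau^{-C_0}\le q_n\le q_0<1/2$ for constants
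$C_0,q_0$, then
\[
 \bar\rho(\hat\mu_F)-R_n=(1+o(1))\,s\tau\sqrt{\frac2{\log\tau}}\;\log\frac{1-q}{1-2q}
 +\frac{q\tau^2}{(1-q)^2}+O(s\log\tau).
\]
If $q=1/2$, then $\bar\rho(\hat\mu_F)\ge s\tau^2-O(s\log\tau)$.
\end{theorem}

\subsection{Interpretations}

Consider nearly black vectors. By \eqref{eq:simple}, any fixed $q\le1/2$ is minimax in white noise
for all $1\ll s\ll n$. It remains minimax over $\cC(\lambda)$ exactly when $\lambda=o(s)$. For
bounded $s$, the false discoveries that occur even without signal contribute the term
$q/(1-q)^2$, and $q_n$ must tend to zero. But then the sparsity $s=\lceil nq_n\rceil$ violates (b).
So no single sequence $q_n$ serves all of $1\le s=o(n)$.

Call an estimator \emph{second-order minimax} if its worst-case risk is
$R_n+o(s\tau\sqrt{\log\tau})$. Theorem \ref{th:second} shows that a fixed $q<1/2$ has this property
exactly when $s\gg\tau/\sqrt{\log\tau}$, and that $q=1/2$ never has it. The choice $q_n=1/\log n$
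comes within $O(s\log\log n)$ of the minimax risk for all $1\le s\le n^{1-\delta}$.

Under dependence, $R_n$ is the minimax risk for the class $\cC(\lambda)$. A particular known
$\Sigma$ may permit a smaller risk. Our proofs do not use control of the FDR itself, which can fail
for correlated two-sided Gaussian tests \citep{Dob}.

\subsection{Penalization by $2k\log(n/k)$}

Let $\pen(l)=2l\log(n/l)$, with $\pen(0)=0$. Let $\hat\mu_P$ retain the $\hat l$ observations of
largest magnitude, where $\hat l$ minimizes
\[
 \sum_{j>l}|y|_{(j)}^2+\pen(l)\qquad\text{over }0\le l\le n/100 .
\]
Some cap on $l$ is necessary, because the criterion vanishes at $l=n$. The estimator does not
depend on $p$, $r$, $s$ or $\Sigma$.

\begin{theorem}\label{th:pen}
{\rm(i)} Let $0\le p<r<\infty$ and $s/n\to0$. If $\lambda\tau^{r-1}=o(H(\tau))$, then
$\bar\rho(\hat\mu_P)\sim R_n$. In white noise this covers every ball with $\liminf s/\tau^p>0$.

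\noindent{\rm(ii)} If $p=0$, $r=2$, $\lambda=1$ and $1\le s=o(n)$, then
$\bar\rho(\hat\mu_P)=R_n+O(s\log\tau+\tau)$. In particular, $\hat\mu_P$ is second-order minimax
throughout this range.
\end{theorem}

Part (i) gives Conjecture 1.2 of ABDJ for all the losses in its statement, and for a larger family
of balls.

\subsection{Contents}

Section \ref{sec:mmx} computes $R_n$. Section \ref{sec:count} contains the main tools, which are
finite-sample bounds on false discoveries and missed signals. Sections \ref{sec:risk} and
\ref{sec:adapt} prove the first-order results. Sections \ref{sec:second} and \ref{sec:pen} prove
Theorems \ref{th:second} and \ref{th:pen}. Section \ref{sec:gauss} collects four elementary
Gaussian estimates, labelled (G1)--(G4).

Throughout, $Z\sim N(0,1)$ and $\pi_u(a)=P(|a+Z|\ge u)$. Constants $c,C>0$ depend only on fixed
parameters. Uniform statements are proved along arbitrary sequences $(\mu,\Sigma)$, so we may pass
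to subsequences.

\section{Minimax Estimation on $\ell_0$, $\ell_p$, $m_p$}\label{sec:mmx}

For $u\ge1$ put $x=s/u^p$. Then
\begin{equation}\label{eq:H}
 \frac{H(u)}{u^r}=
 \begin{cases}
  s&\text{on }\ell_0,\\
  \lfloor x\rfloor+(x-\lfloor x\rfloor)^{r/p}&\text{on }\ell_p,\\
  \sum_{l\le n}(1\wedge x/l)^{r/p}&\text{on }m_p.
 \end{cases}
\end{equation}
The middle case follows from convexity in the variables $|\mu_i|^p\in[0,u^p]$. The other two are
immediate. Hence $H(u)/u^r\asymp x$ for $x\ge1$, and $H(u)/u^r\asymp x^{r/p}$ for $x<1$. If
$x\to\infty$, then $H(u)/u^r\sim x/\gamma_{rp}$.

Let $\mu^u\in\Theta_n$ attain $H(u)$, with decreasing entries in $[0,u]$, of which at least
$\lfloor x\rfloor$ equal $u$. For $0<\eps<1$, form $\mu^{u,\eps}$ by keeping its first
$M\lceil x\rceil$ entries and multiplying them by $1-\eps$. Since $\sum_ll^{-r/p}$ converges, we
can choose $M=M(\eps)$ so that
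\begin{equation}\label{eq:hidden}
 \|\mu^{u,\eps}\|_0\le M\lceil s\rceil,\qquad \|\mu^{u,\eps}\|_\infty\le(1-\eps)u,\qquad
 \|\mu^{u,\eps}\|_r^r\ge(1-\eps)^{r+1}H(u).
\end{equation}

In white noise, results of the following kind are due to \citet{DJHS}, \citet{DJ}, \citet{J94a}
and \citet{Zhang}. We give a short proof that covers all our cases. It uses the standard prior with
one spike in each of several independent blocks.

\begin{lemma}\label{lem:spike}
Suppose that $\Theta_n$ contains a vector whose nonzero entries are $a_1,\dots,a_m>0$, and that
$N=\lfloor n/m\rfloor\ge2$. Let $Z_i$ be independent standard normal variables. For every $J\ge1$,
\[
 R_n\ge(1-J^{-1/r})^r\sum_{j=1}^ma_j^r\,
 P\Big\{\sum_{i=2}^Ne^{a_j(Z_i-Z_1-a_j)}\ge J\Big\}.
\]
\end{lemma}

\begin{proof}
Take $\Sigma=I$ and $m$ disjoint blocks of size $N$. Independently for each $j$, place $a_j$ at a
uniformly chosen position of block $j$. Consider one block, with amplitude $a$. Put
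$\Lambda_i=e^{ay_i-a^2/2}$ and $\Lambda_i'=\sum_{l\ne i}\Lambda_l$. With $E_0$ denoting expectation
under zero mean in this block, its contribution to the Bayes risk is
\[
 N^{-1}\sum_iE_0\big[\Lambda_i|\hat\mu_i-a|^r+\Lambda_i'|\hat\mu_i|^r\big].
\]
On $\{\Lambda_i'\ge J\Lambda_i\}$ the integrand is at least $\Lambda_ia^r(1-J^{-1/r})^r$. To see
this, consider separately $|\hat\mu_i|\ge aJ^{-1/r}$ and $|\hat\mu_i|<aJ^{-1/r}$. The factor
$\Lambda_i$ changes the mean of $y_i$ to $a$, which gives the stated probability.
\end{proof}

\begin{proposition}\label{prop:mmx}
For any $\lambda_n\in[1,n]$, $R_n\sim H(\tau)$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:spike} to $\mu^{\tau,\eps}$, for which $N\ge ce^{\tau^2/2}$. Each sum of
exponentials is at least $\#\{2\le i\le N:Z_i\ge Z_1+(1-\eps)\tau\}$, and this count tends to
infinity in probability. Letting $J\to\infty$ and $\eps\to0$ gives $R_n\ge(1-o(1))H(\tau)$.

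If $s<\tau^p$, all entries of $\mu$ are below $\tau$, so the zero estimator has worst-case risk
$H(\tau)$. If $s\ge\tau^p$, use hard thresholding at $u=\{\tau^2+2(p+1)\log\tau\}^{1/2}$. Then
$u-\tau\to0$ and $n\tP(u)\le s\tau^{-p-1}=o(H(\tau)/\tau^r)$. By (G2), the risk is at most
\[
 \sum_i\big\{|\mu_i|^r(1-\pi_u(\mu_i))+u^r\pi_u(\mu_i)\big\}+o(H(\tau)).
\]
By (G3) and (G4), applied with $\tau$ in place of $t$, this is at most $(1+o(1))H(\tau)$. Only the
marginal laws of the noise were used.
\end{proof}

\section{False Discoveries and Missed Signals}\label{sec:count}

The loss of $\hat\mu_F$ is $L_0+L_1$, where
\[
 L_0=\sum_{i\notin S}|\mu_i|^r,\qquad L_1=\sum_{i\in S}|z_i|^r .
\]
We bound the two parts directly. Split the coordinates into a set $A$ of signals and a set $B$ of
nearly null coordinates. Fix real numbers $0<k_0<K<n/q$, and put $t_+=t[k_0]$ and $t_-=t[K]$. In
this section we assume that, for some $\eps>0$ and $0\le\delta\le\eps/4$,
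\begin{equation}\label{eq:setup}
 q\le1-3\eps,\qquad |A|\le\eps K,\qquad
 \pi_u(\mu_i)\le(1+\delta)\pi_u(0)\quad(i\in B,\ 0\le u\le t_+).
\end{equation}
Write
\begin{gather*}
 D_\pm=\#\{i\in A:|y_i|\ge t_\pm\},\qquad N_B(\nu)=\#\{i\in B:|y_i|\ge t[\nu]\},\\
 V=N_B(\hat k),\qquad k_*=\lceil k_0\rceil-1,\qquad \omega=E[\hat k;\,\hat k>K].
\end{gather*}
Thus $V$ counts false discoveries, and $k_*=0$ when $k_0\le1$. If $\hat k<k_0$, then $V\le k_*$.
If $\hat k\le K$, then $\hat k\le D_-+V$. Finally, $EN_B(\nu)\le(1+\delta)q\nu$ for $\nu\ge k_0$.

\subsection{Correlated noise}

We use a Gaussian Brascamp--Lieb inequality in the form given by \citet[Theorem 1(i)]{CDP}. If
$z\sim N_n(0,\Sigma)$ with $\Sigma\in\cC(\lambda)$, and the $f_i$ are nonnegative and measurable,
then
\[
 E\prod_if_i(z_i)\le\prod_i\big(Ef_i(z_i)^\lambda\big)^{1/\lambda}.
\]
Applied to exponentials of indicators, it shows that $X=N_B(\nu)$ satisfies
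\begin{equation}\label{eq:mgf}
 Ee^{\theta X/\lambda}\le\exp\{(e^\theta-1)EX/\lambda\}\qquad(\theta\in\mathbb R).
\end{equation}

\begin{lemma}\label{lem:dep}
With constants depending only on $\eps$,
\[
 \omega\le Cq\lambda e^{-cK/\lambda},\qquad
 EV\le\frac{(q+\eps)ED_-+k_*+Cq\lambda}{1-q-\eps}.
\]
\end{lemma}

\begin{proof}
For $x\ge k_0$ put $\Delta(x)=\sup_{\nu\ge x}\{N_B(\nu)-(q+\eps)\nu\}_+$. We first show that
\begin{equation}\label{eq:Delta}
 E\Delta(x)\le Cq\lambda e^{-cx/\lambda}.
\end{equation}
Let $\nu_j=x(1+\eps/4)^j$, $X_j=N_B(\nu_j)$ and $a_j=(q+3\eps/4)\nu_j$. For
$\nu_{j-1}\le\nu\le\nu_j$ we have $N_B(\nu)\le X_j$ and $(q+\eps)\nu\ge a_j$. Hence
$\Delta(x)\le\sum_{j\ge1}(X_j-a_j)_+$.

Choose $\theta>0$ with $e^\theta-1=(1+\eps/4)\theta$. For $X,a\ge0$,
\[
 (X-a)_+\le(\lambda/\theta)\,e^{-\theta a/\lambda}\,(e^{\theta X/\lambda}-1).
\]
Let $m_j=EX_j\le(1+\eps/4)q\nu_j$. Using \eqref{eq:mgf} and $e^v-1\le ve^v$, we obtain
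\[
 E(X_j-a_j)_+\le(1+\tfrac\eps4)m_j
 \exp\Big\{\frac\theta\lambda\big[(1+\tfrac\eps4)m_j-a_j\big]\Big\}
 \le2q\nu_j\exp\Big\{-\frac{\theta\eps\nu_j}{4\lambda}\Big\}.
\]
Summing over the geometric sequence $\nu_j$ gives \eqref{eq:Delta}.

If $\hat k>K$, then
\[
 \hat k\le|A|+(q+\eps)\hat k+\Delta(K)\le(1-\eps)\hat k+\Delta(K).
\]
So $\omega\le E\Delta(K)/\eps$. If $\hat k\le K$, then
$V\le k_*+(q+\eps)(D_-+V)+\Delta(k_0)$. Solve for $V$, take expectations, and add $\omega$.
\end{proof}

\subsection{White noise}

Under independence the constant term can be found exactly. Put
\[
 f(q,d)=\sum_{j\ge1}(d+j)q^j=\frac{qd}{1-q}+\frac q{(1-q)^2}.
\]
The recursion in the next proof is the one that gives the expected number of false rejections
when the non-null $p$-values are zero; see \citet{FR}.

\begin{lemma}\label{lem:white}
If $\Sigma=I$, then
\[
 f(q,ED_+)-\frac{Cq(ED_++1)(|A|+1)}n-k_*\ \le\ EV\ \le\ f\big((1+\delta)q,ED_-\big)+k_*+\omega .
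\]
\end{lemma}

\begin{proof}
Let $U_1,\dots,U_m$ be independent uniform variables, let $d\ge0$, and suppose $a(d+m)\le1$.
Define
\[
 W_{m,d}(a)=\max\big\{0\le v\le m:\ \#\{i:U_i\le a(d+v)\}\ge v\big\}.
\]
Abbreviate this to $W$. By maximality, exactly $W$ of the $U_i$ are at most $a(d+W)$.

Let $W'$ be $W_{m-1,d+1}(a)$ computed from $U_2,\dots,U_m$. Replacing $U_1$ by zero turns $W$ into
$1+W'$. So $W\le1+W'$, with equality if $U_1\le a(d+1+W')$. It follows that $U_1\le a(d+W)$ if and
only if $U_1\le a(d+1+W')$. By independence and symmetry, $EW=ma(d+1+EW')$. Iterating,
\begin{equation}\label{eq:FR}
 EW_{m,d}(a)=\sum_{j\ge1}(d+j)\,m(m-1)\cdots(m-j+1)\,a^j .
\end{equation}

Now take $m=|B|$ and $U_i=\pi_{|y_i|}(\mu_i)$ for $i\in B$. These variables are uniform,
independent, and independent of $D_\pm$.

Suppose $k_0\le\hat k\le K$. Each false discovery then has
$U_i\le(1+\delta)q\hat k/n\le(1+\delta)q(D_-+V)/n$. Hence $V\le W_{m,D_-}((1+\delta)q/n)$, and
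\eqref{eq:FR} gives the upper bound.

For the lower bound, let $W=W_{m,D_+}(q/n)$ and $l=D_++W$. Since $\pi_{t[l]}(\mu_i)\ge ql/n$, we
have $N_B(l)\ge W$. If $l\ge k_0$, at least $l$ observations reach $t[l]$, so $\hat k\ge l$ and
$V\ge W$. If $l<k_0$, then $W\le k_*$. In either case $V\ge W-k_*$. Now apply \eqref{eq:FR},
together with
\[
 m(m-1)\cdots(m-j+1)/n^j\ge1-j(|A|+j)/n. \qedhere
\]
\end{proof}

\subsection{Missed signals}

The next lemma needs no lower bound on the number of discoveries and holds for every $\Sigma$.

\begin{lemma}\label{lem:miss}
Let $\hat S$ index the $\hat l$ observations of largest magnitude, where $\hat l$ is random. Let
$u\ge1$ satisfy $n\tP(u)\le k_0$. Suppose that on an event $\mathcal E$,
\begin{equation}\label{eq:rank}
 |y|_{(l)}^2\le u^2+2\log_+(k_0/l)\qquad\text{for all }l>\hat l .
\end{equation}
Then
\[
 E\Big[\sum_{i\notin\hat S}|\mu_i|^r;\,\mathcal E\Big]
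 \le\sum_i|\mu_i|^r(1-\pi_u(\mu_i))+Ck_*u^r .
\]
For $\hat\mu_F$, condition \eqref{eq:rank} always holds with $u=t_+$.
\end{lemma}

\begin{proof}
The coordinates with $|y_i|\le u$ are accounted for by the first sum. Let
$T=\{i\notin\hat S:|y_i|>u\}$ on $\mathcal E$, and let $T$ be empty otherwise. Every member of $T$
has rank below $k_0$, so $|T|\le k_*$. We may assume $k_*\ge1$, and then $k_0\le2k_*$. We have
\[
 \sum_{i\in T}|y_i|^r\le\sum_{l\le k_*}\{u^2+2\log(k_0/l)\}^{r/2}\le Ck_*u^r .
\]
By (G2), $E\sum_{T}|z_i|^r\le Ck_*u^r$ as well. Now use $|\mu_i|^r\le2^r(|y_i|^r+|z_i|^r)$. The last
assertion follows from (G1), since $|y|_{(l)}<t[l]$ for $l>\hat k$.
\end{proof}

\section{The Risk Function}\label{sec:risk}

Theorem \ref{th:risk} is the sum of the two parts of the following proposition.

\begin{proposition}\label{prop:parts}
Suppose $\limsup q_n<1$. The following hold uniformly over $\Sigma\in\cC(\lambda)$ and
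$h(\mu)\le\kappa$.

\noindent{\rm(i)} If $q\lambda=O(\kappa\vee1)$, then $EL_0=t^r\{h(\mu)-d(\mu)+o(\kappa)\}$.

\noindent{\rm(ii)} If $\lambda=1$ or $q\lambda=o(\kappa)$, then
$EL_1=t^r\{f(q,d(\mu))+o(\kappa+q)\}$.
\end{proposition}

\begin{proof}
We apply Section \ref{sec:count} with
\begin{equation}\label{eq:choice}
 k=\kappa\vee1,\qquad k_0=k/t,\qquad K=kt^{3r+1},\qquad A=\{i:|\mu_i|>t^{-2}\}.
\end{equation}
By \eqref{eq:H}, $ct^{-p}\le k/(s\vee1)\le C$. Thus $k=o(n)$ and $qk/n=e^{-t^2/2}t^{O(1)}$, and
(G1) gives $t_\pm=t+o(1)$. On $A$ we have $w_i\ge t^{-3r}$, so $|A|\le\kappa t^{3r}\le K/t$. By
(G3), condition \eqref{eq:setup} holds with $\delta=C/t$, for every small fixed $\eps$ and all
large $n$. Also $k_*\le\kappa/t$, and by (G4),
\begin{equation}\label{eq:D}
 ED_\pm=d(\mu)+o(\kappa).
\end{equation}

\emph{Part} (i). Lemma \ref{lem:miss} and (G4) give the upper bound. For the lower bound, Lemma
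\ref{lem:dep} gives $P(\hat k>K)\le\omega/K\to0$. Therefore, uniformly in $i$,
\[
 P(i\notin S)\ge1-\pi_{t_-}(\mu_i)-P(\hat k>K)=\Phi(t-|\mu_i|)-o(1).
\]
Multiply by $|\mu_i|^r\ge t^rw_i$ and sum.

\emph{Part} (ii). Under either hypothesis, Lemma \ref{lem:dep} gives $\omega=o(\kappa+q)$. We claim
that
\begin{equation}\label{eq:EV}
 EV=f(q,d(\mu))+o(\kappa+q).
\end{equation}
For $\lambda=1$ this follows from Lemma \ref{lem:white} and \eqref{eq:D}. Indeed, the error term in
the lower bound there is at most $Cqk(\kappa t^{3r}+1)/n=o(\kappa+q)$.

Suppose next that $q\lambda=o(\kappa)$. Then $q=o(\kappa)$, so the claim is that
$EV=qd(\mu)/(1-q)+o(\kappa)$. The upper bound follows from Lemma \ref{lem:dep} on letting
$\eps\to0$. The lower bound is trivial if $q\to0$, so assume that $q$ stays away from zero. Then
$k=\kappa\to\infty$, $\lambda=o(k)$ and $|A|=o(n)$.

For fixed $a>0$, the count $X=N_B(ak)$ has mean at least $(1-o(1))qak$. Taking $\theta=-\eps$ in
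\eqref{eq:mgf} gives
\[
 P\{X\le(1-\eps)EX\}\le\exp\{-\eps^2EX/(2\lambda)\}\to0 .
\]
By monotonicity of $N_B$ and a finite grid, $N_B(\nu)\ge q\nu-o_P(k)$ uniformly for $\nu\le Mk$,
for every fixed $M$. Since $E\hat k\le ED_-+EV+\omega=O(k)$, it follows that
$V\ge q\hat k-o_P(k)$.

An unselected coordinate with $|y_i|\ge t_+$ has rank below $k_0$. Hence $\hat k\ge D_++V-k_*$, and
\[
 \{qD_+-(1-q)V\}_+=o_P(k).
\]
The left side is at most $D_+$, and $D_+/k$ is uniformly integrable. Indeed, at most $2^r\kappa$
coordinates have $|\mu_i|>t/2$, and by (G4) the others contribute $o(\kappa)$ to $ED_+$. So
$(1-q)EV\ge qED_+-o(\kappa)$, which completes the proof of \eqref{eq:EV}.

It remains to turn counts into losses. The selected signals contribute
\[
 E\sum_{i\in S\cap A}|z_i|^r\le t^{r/2}(ED_-+\omega)+|A|\,E\big[|Z|^r;|Z|>\sqrt t\,\big]
 =o((\kappa+q)t^r).
\]
On $\{\hat k\le K\}$, each $i\in S\cap B$ has $|z_i|\ge t_--t^{-2}$. Together with (G2) at $u=t_+$,
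this gives
\[
 (t_--t^{-2})^r(EV-\omega)\le E\sum_{i\in S\cap B}|z_i|^r\le t_+^rEV+Cqk_0t^{r-2}.
\]
Since $qk_0\le(\kappa+q)/t$, part (ii) follows from \eqref{eq:EV}.
\end{proof}

\section{Adaptive Minimaxity}\label{sec:adapt}

\subsection{Proof of Corollary \ref{cor:const}}

Let $x=s/t^p$. In both parts $\kappa\sim x/\gamma_{rp}$ and $H(t)/H(\tau)\sim(t/\tau)^{r-p}$. By
Theorem \ref{th:risk} and Proposition \ref{prop:mmx}, it suffices to show that for bounded $\beta$,
\[
 \sup_{\Theta_n}\{h+\beta d\}=\kappa+\beta_+x+o(\kappa).
\]
A vector in $\Theta_n$ has at most $(1-\eps)^{-p}x$ entries of size $(1-\eps)t$ or more. So
$0\le d\le(1-\eps)^{-p}x+o(\kappa)$, and the upper bound follows. For the lower bound, use
$\mu^{t,\eps}$ when $\beta\le0$. It has $h\ge(1-\eps)^{r+1}\kappa$ and $d=o(\kappa)$. When
$\beta>0$, use $\mu^{(1+\eps)t}$. It has $h\ge(1+\eps)^{-r}\kappa$ and
$d\ge(1-o(1))\lfloor(1+\eps)^{-p}x\rfloor$. Let $\eps\to0$. \qed

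\subsection{Proof of Theorem \ref{th:iff}}

\emph{Sufficiency.} Conditions (b) and (c) give $q\lambda=o(\kappa)$. Since $0\le d\le h\le\kappa$
on $\Theta_n$, Theorem \ref{th:risk} and (a) give $\bar\rho(\hat\mu_F)\le(1+o(1))H(t)$. By (b), this
is asymptotic to $R_n$.

\medskip
\emph{Necessity.} Assume $\bar\rho(\hat\mu_F)\sim H(\tau)$, and pass to a subsequence along which
$q_n\to q_\infty$.

$1^\circ$. We exclude $q_\infty=1$. Take $\Sigma=I$ and $\mu=\mu^{2\tau}$. At least
$j=\lfloor s/(2\tau)^p\rfloor$ entries of $\mu$ equal $2\tau$, and $j+1\ge cH(\tau)/\tau^r$. For
given data, $L_1$ is nondecreasing in $q$. Applying Proposition \ref{prop:parts}(ii) at a fixed
level $q_0<1$, we find
\[
 \bar\rho(\hat\mu_F)\ge(1-o(1))\frac{q_0}{1-q_0}(j+1)\tau^r .
\]
This exceeds $2H(\tau)$ if $q_0$ is close enough to one, a contradiction.

$2^\circ$. So $q_\infty<1$. Apply Theorem \ref{th:risk} with $\Sigma=I$ and $\mu=\mu^{t,\eps}$, and
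let $\eps\to0$. This gives
\[
 \bar\rho(\hat\mu_F)\ge(1-o(1))\{H(t)+qt^r\}.
\]
Since $H(t)\ge H(\tau)$, we obtain (b) and $q=o(\kappa)$. If $q_\infty>1/2$, then
$\kappa\to\infty$, and Corollary \ref{cor:const}(i) with $\lambda=1$ gives a contradiction. This
proves (a).

$3^\circ$. Suppose that (c) fails, so that $q\lambda\ge c_0\kappa$ along a further subsequence. Put
$b=\lfloor c_0\kappa/(4q)\rfloor$. Then $b\to\infty$, $b\le\lambda/4\le n/4$ and $qb\asymp\kappa$.

Take $\mu=\mu^{t,\eps}$. Among its zero coordinates choose $J=\lfloor n/(2b)\rfloor\ge n/(4b)$
disjoint blocks of size $b$. Let the noise be constant within each block, and otherwise
independent. Then $\Sigma\in\cC(b)\subset\cC(\lambda)$. Proposition \ref{prop:parts}(i), applied
with $b$ in place of $\lambda$, gives
\[
 EL_0\ge(1-\eps)^{r+1}H(t)(1-o(1)).
\]
A block whose common value reaches $t[b]$ in magnitude is selected. The probability that some block
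does so is $1-(1-qb/n)^J\ge1-e^{-q/4}\ge q/5$. Moreover $n/(qb)\ge\max(1/q,\,ce^{\tau^2/2})$, so
$t[b]\ge t/2$ for large $n$. Therefore
\[
 EL_1\ge(q/5)\,b\,(t/2)^r\ge c_1H(t),
\]
with $c_1>0$ independent of $\eps$. For small $\eps$ the two bounds contradict
$\bar\rho(\hat\mu_F)\sim H(\tau)$. \qed

\section{Second-Order Risk}\label{sec:second}

In this section $p=0$, $r=2$ and $\Sigma=I$.

\subsection{A one-dimensional problem}

Put
\[
 \psi(\theta)=\min_{x\ge0}\{2\tau x+\theta\tau^2\tP(x)\}.
\]
For large $\tau$, the minimum is attained at $x_\theta=\{2\log(\theta\tau/\sqrt{8\pi})\}^{1/2}$.
Uniformly for $\theta$ in compact subsets of $(0,\infty)$, it follows that
\begin{equation}\label{eq:psi}
 \psi(\theta)\sim2\tau\sqrt{2\log\tau},\qquad
 \psi'(\theta)=\tau^2\tP(x_\theta)\sim\frac\tau\theta\sqrt{\frac2{\log\tau}} .
\end{equation}

\begin{lemma}\label{lem:calc}
Let $0\le\chi\le\chi_0<1$ and $v,v'=\tau+O(\log\tau/\tau)$. Define
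\[
 g_\chi(a;v,v')=a^2\Phi(v-a)+\chi\tau^2\Phi(a-v').
\]
Its supremum over $a\ge0$ and its supremum over $\tau/2\le a\le\tau$ are both
$\tau^2-\psi(1-\chi)+O(\log\tau)$.
\end{lemma}

\begin{proof}
Write $a=\tau-x$, $x_1=2\sqrt{\log\tau}$ and $\zeta=(\log\tau)^{3/2}/\tau$. For $0\le x\le x_1$, (G3)
gives
\[
 g_\chi=\tau^2-2\tau x-(1-\chi+O(\zeta))\tau^2\tP(x)+O(\log\tau).
\]
Since $x_\theta<x_1$ and $\zeta\psi'=O(\log\tau)$, the supremum over this range has the stated
value.

The remaining ranges give less. For $x_1<x\le\tau$ we have $g_\chi\le(\tau-x_1)^2+O(1)$, which is
below $\tau^2-\psi(1)$ by \eqref{eq:psi}, because $4>2\sqrt2$. For $a>\tau$ we have
$g_\chi\le\{(1+\chi)/2+o(1)\}\tau^2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:second}}

Let $\tau^{-C_0}\le q\le1/2$ and $\chi=q/(1-q)$. Apply Section \ref{sec:count} with
\begin{equation}\label{eq:choice2}
 A=\{i:\mu_i\ne0\},\qquad \delta=0,\qquad k_0=s/\tau^2,\qquad K=s\tau .
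\end{equation}
By (G1), $t_\pm=\tau+O(\log\tau/\tau)$. By Lemma \ref{lem:dep}, $\tau^2(k_*+\omega)=O(s)$. Lemma
\ref{lem:white} therefore gives $EV=O(s)$ and
\[
 \chi\sum_{i\in A}\Phi(|\mu_i|-t_+)-O(s/\tau^2)\ \le\ EV-\frac q{(1-q)^2}\ \le\
 \chi\sum_{i\in A}\Phi(|\mu_i|-t_-)+O(s/\tau^2).
\]
By (G2), $t_-^2(EV-\omega)\le EL_1\le t_+^2EV+O(s)$. Hence
\begin{equation}\label{eq:L1}
 EL_1=\tau^2EV+O(s\log\tau).
\end{equation}

Lemma \ref{lem:miss} gives $EL_0\le\sum_{i\in A}\mu_i^2\Phi(t_+-|\mu_i|)+O(s)$. Adding, we get
\[
 \bar\rho(\hat\mu_F)\le s\sup_{a\ge0}g_\chi(a;t_+,t_-)+\frac{q\tau^2}{(1-q)^2}+O(s\log\tau).
\]
Conversely, let $\mu$ have $s$ entries equal to $a\in[\tau/2,\tau]$. Then
\[
 EL_0\ge sa^2\{1-\pi_{t_-}(a)-\omega/K\}=sa^2\Phi(t_--a)-O(s).
\]
This gives the matching lower bound, with $g_\chi(a;t_-,t_+)$. For $q\le q_0<1/2$, Lemma
\ref{lem:calc} now yields
\begin{equation}\label{eq:fdr2}
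 \bar\rho(\hat\mu_F)=s\{\tau^2-\psi(1-\chi)\}+\frac{q\tau^2}{(1-q)^2}+O(s\log\tau).
\end{equation}
For $q=1/2$ we have $\chi=1$. Taking $s$ entries equal to $2\tau$ in \eqref{eq:L1} gives
$\bar\rho(\hat\mu_F)\ge s\tau^2-O(s\log\tau)$.

Next we show that
\begin{equation}\label{eq:R2}
 R_n=s\{\tau^2-\psi(1)\}+O(s\log\tau).
\end{equation}
The upper bound is \eqref{eq:fdr2} with $q=\tau^{-2}$. For the lower bound, use Lemma
\ref{lem:spike} with $s$ entries equal to $a\in[\tau/2,\tau]$ and with $J=\tau^4$. Here
$N\asymp e^{\tau^2/2}$, so $N\tP(\tau-2\log\tau/\tau)\asymp\tau$. Outside an event of probability
at most $e^{-c\tau}$, we thus have $\max_{2\le i\le N}Z_i\ge\tau-2\log\tau/\tau$. If also
$Z_1+a\le v:=\tau-10\log\tau/\tau$, then the sum of exponentials in the lemma is at least $\tau^4$.
Hence
\[
 R_n\ge s\{a^2\Phi(v-a)-O(1)\},
\]
and Lemma \ref{lem:calc} with $\chi=0$ gives \eqref{eq:R2}.

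Finally, subtract \eqref{eq:R2} from \eqref{eq:fdr2}. Integrating \eqref{eq:psi} gives
\[
 \psi(1)-\psi(1-\chi)\sim\tau\sqrt{\frac2{\log\tau}}\;\log\frac1{1-\chi},
\]
and $1/(1-\chi)=(1-q)/(1-2q)$. \qed

\section{The Penalized Estimator}\label{sec:pen}

We prove Theorem \ref{th:pen} by comparison with FDR thresholding at the level $q=5/\tau$. The
symbols $t$, $\kappa$, $S$ and $L_1$ refer to this level. Note that $t=\tau+O(\log\tau/\tau)$.

Choose $A,k_0,K$ by \eqref{eq:choice} for part (i), and by \eqref{eq:choice2} for part (ii). Put
$u^2=2\log(n/k_0)$. In both cases
\[
 u=\tau+O(\log\tau/\tau),\qquad n\tP(u)\le k_0,\qquad 2\log(n/K)\sim\tau^2 .
\]
Let $\hat k'$, $S'$ and $\omega'$ refer to the auxiliary level $0.9$, with the same $A,k_0,K$.
Condition \eqref{eq:setup} holds at that level too, so
$\omega'\le C\lambda e^{-cK/\lambda}$. Write $S_P$ for the set retained by $\hat\mu_P$, and
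$\bar l=\lfloor n/100\rfloor$.

\subsection{Retained coordinates}

Let $\beta_l^2=\pen(l)-\pen(l-1)$, so that $\beta_l^2\ge2\log(n/l)-2$. If $\hat l\ge1$, comparison
with $\hat l-1$ gives $|y|_{(\hat l)}\ge\beta_{\hat l}$. By (G1),
\[
 2\tP(\beta_l)\le\frac{2.2}{\beta_l}\cdot\frac ln .
\]
We have $\beta_l\ge2.6$ for $l\le\bar l$, and $\beta_l\ge\tau/2$ for $l\le K$. The first bound shows
that $S_P\subset S'$ always. The second shows that $S_P\subset S$ when $\hat k'\le K$. By (G2),
\[
 E\sum_{i\in S_P}|z_i|^r\le EL_1+u^r\omega'+Ck_0u^{r-2}.
\]

\subsection{Discarded coordinates}

Suppose that $\hat l<l\le\bar l$. Minimality of $\hat l$ and concavity of $\pen$ give
\[
 (l-\hat l)\,|y|_{(l)}^2\le\pen(l)-\pen(\hat l)\le(l-\hat l)\pen(l)/l .
\]
So $|y|_{(l)}^2\le2\log(n/l)=u^2+2\log(k_0/l)$. Since $\bar l\ge k_0$, condition \eqref{eq:rank}
holds on $\mathcal E=\{\hat l<\bar l\}$, and Lemma \ref{lem:miss} applies.

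On $\mathcal E^c$ we have $\hat k'\ge\bar l>K\ge|A|$. Hence $nP(\mathcal E^c)\le C\omega'$, and
$\sum_{i\notin S_P}|y_i|^r\le\sum_{i\in B}|y_i|^r$ on this event. Since $|\mu_i|\le1$ on $B$, the
discarded coordinates contribute at most $C\sum_{i\le n}(1+|z_i|^r)$ there. Apply (G2) to the set
that contains all indices on $\mathcal E^c$ and is empty on $\mathcal E$. Collecting terms, we obtain
\begin{equation}\label{eq:penbound}
 \rho(\hat\mu_P;\mu,\Sigma)\le\sum_i|\mu_i|^r(1-\pi_u(\mu_i))+EL_1
 +C\tau^r(k_*+\omega'+k_0\tau^{-2}).
\end{equation}

\subsection{Conclusion}

In part (i), $H(t)\sim H(\tau)$, and the hypothesis says that $\lambda=o(\kappa\tau)$. Thus
$q\lambda=o(\kappa)$. Since $q\to0$, Proposition \ref{prop:parts}(ii) gives $EL_1=o(H(\tau))$. For
large $n$ we have $K/\lambda\ge t^{3r}$, so $\omega'\le C\kappa te^{-ct^{3r}}=o(\kappa)$. Also
$k_*=o(\kappa)$, and $k_0\tau^{-2}=o(\kappa)$ because $\kappa\tau\to\infty$. By (G4), the first sum
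in \eqref{eq:penbound} is at most $(1+o(1))H(\tau)$. This proves (i).

In part (ii), the last term of \eqref{eq:penbound} is $O(s)$. The bounds on $EL_1$ in Section
\ref{sec:second} give
\[
 \bar\rho(\hat\mu_P)\le s\sup_{a\ge0}g_\chi(a;u,t_-)+O(q\tau^2+s\log\tau),\qquad \chi=O(1/\tau).
\]
By \eqref{eq:psi}, $\psi(1)-\psi(1-\chi)=O(1)$. Lemma \ref{lem:calc} and \eqref{eq:R2} complete the
proof. \qed

\section{Gaussian Tails and Quantiles}\label{sec:gauss}

\noindent\textbf{(G1)} For $u\ge0$, the function
$e^{u^2/2}\tP(u)=\int_0^\infty e^{-ux}\phi(x)\,dx$ is decreasing, is of order $1/(1+u)$, and is at
most $\phi(0)/u$. Consequently
\[
 t[\nu]^2\le t[\nu']^2+2\log(\nu'/\nu)\qquad(0<\nu\le\nu'\le n/q).
\]
It also follows that if $t\to\infty$ and $\tP(u)=e^{-t^2/2}t^{O(1)}$, then $u=t+O(\log t/t)$.

\medskip
\noindent\textbf{(G2)} For any random set $T$ of indices and any $u\ge1$,
\[
 E\sum_{i\in T}|z_i|^r\le u^rE|T|+Cnu^{r-2}\tP(u).
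\]
Indeed, $|z_i|^r\le u^r+(|z_i|^r-u^r)_+$. By (G1), $\tP(u+x)\le e^{-ux}\tP(u)$, and so
\[
 E(|Z|^r-u^r)_+=2r\int_0^\infty(u+x)^{r-1}\tP(u+x)\,dx\le Cu^{r-2}\tP(u).
\]

\medskip
\noindent\textbf{(G3)} The hazard bound $\phi(v)/\tP(v)\le1+v_+$ gives
\[
 |\log\tP(u+\alpha)-\log\tP(u)|\le|\alpha|(1+u+|\alpha|)\qquad(u\ge0).
\]
Since $\pi_u(0)\le\pi_u(a)\le2\tP(u-|a|)$, it follows that $\pi_u(a)\le(1+C/t)\pi_u(0)$ whenever
$t\ge1$, $|a|\le t^{-2}$ and $0\le u\le2t$.

\medskip
\noindent\textbf{(G4)} Let $t\to\infty$, $u-t\to0$ and $w(a)=(1\wedge|a|/t)^r$. Then
\begin{align*}
 |a|^r(1-\pi_u(a))&=t^rw(a)\{\Phi(t-|a|)+o(1)\}&&\text{uniformly in }a,\\
 \pi_u(a)&=w(a)\{\Phi(|a|-t)+o(1)\}&&\text{uniformly in }|a|>t^{-2}.
\end{align*}
To see this, note that $\pi_u(a)=\Phi(|a|-t)+o(1)$ uniformly in $a$. This gives the first line for
$|a|\le t+\sqrt t$, and the second for $|a|\ge t-\sqrt t$. If $|a|>t+\sqrt t$, both sides of the
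first line are $o(t^r)$. If $t^{-2}<|a|<t-\sqrt t$, then $\Phi(|a|-t)=o(1)$ and
$\pi_u(a)\le2\tP(\sqrt t/2)=o(t^{-3r})$, while $w(a)\ge t^{-3r}$.

\begin{thebibliography}{99}\small

\bibitem[Abramovich and Benjamini(1996)]{AB}
Abramovich, F. and Benjamini, Y. (1996). Adaptive thresholding of wavelet coefficients.
\emph{Comput. Statist. Data Anal.} \textbf{22}, 351--361.

\bibitem[Abramovich et al.(2006)]{ABDJ}
Abramovich, F., Benjamini, Y., Donoho, D.~L. and Johnstone, I.~M. (2006). Adapting to unknown
sparsity by controlling the false discovery rate. \emph{Ann. Statist.} \textbf{34}, 584--653.
arXiv:math/0505374.

\bibitem[Benjamini and Hochberg(1995)]{BH}
Benjamini, Y. and Hochberg, Y. (1995). Controlling the false discovery rate: a practical and
powerful approach to multiple testing. \emph{J. Roy. Statist. Soc. B} \textbf{57}, 289--300.

\bibitem[Chen et al.(2015)]{CDP}
Chen, W.-K., Dafnis, N. and Paouris, G. (2015). Improved H\"older and reverse H\"older inequalities
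for Gaussian random vectors. \emph{Adv. Math.} \textbf{280}, 643--689. arXiv:1306.2410.

\bibitem[Dobriban(2026)]{Dob}
Dobriban, E. (2026). The Benjamini--Hochberg procedure can fail to control the FDR for correlated
two-sided Gaussian tests. arXiv:2607.12208.

\bibitem[Donoho and Johnstone(1994)]{DJ}
Donoho, D.~L. and Johnstone, I.~M. (1994). Minimax risk over $\ell_p$-balls for $\ell_q$-error.
\emph{Probab. Theory Related Fields} \textbf{99}, 277--303.

\bibitem[Donoho et al.(1992)]{DJHS}
Donoho, D.~L., Johnstone, I.~M., Hoch, J.~C. and Stern, A.~S. (1992). Maximum entropy and the
nearly black object. \emph{J. Roy. Statist. Soc. B} \textbf{54}, 41--81.

\bibitem[Finner and Roters(2001)]{FR}
Finner, H. and Roters, M. (2001). On the false discovery rate and expected type I errors.
\emph{Biometrical J.} \textbf{43}, 985--1005.

\bibitem[Guo et al.(2022)]{GWM}
Guo, Y., Weng, H. and Maleki, A. (2022). Signal-to-noise ratio aware minimaxity and higher-order
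asymptotics. arXiv:2211.05954.

\bibitem[Han(2026)]{Han}
Han, D. (2026). Higher-order risk comparisons of oracle-calibrated global--local priors.
arXiv:2610.24352.

\bibitem[Jiang and Zhang(2013)]{JZ}
Jiang, W. and Zhang, C.-H. (2013). Adaptive threshold estimation by FDR. arXiv:1312.7840.

\bibitem[Johnstone(1994a)]{J94a}
Johnstone, I.~M. (1994a). Minimax Bayes, asymptotic minimax and sparse wavelet priors. In
\emph{Statistical Decision Theory and Related Topics V}, 303--326. Springer.

\bibitem[Johnstone(1994b)]{J94b}
Johnstone, I.~M. (1994b). On minimax estimation of a sparse normal mean vector.
\emph{Ann. Statist.} \textbf{22}, 271--289.

\bibitem[Su and Cand\`es(2016)]{SC}
Su, W. and Cand\`es, E. (2016). SLOPE is adaptive to unknown sparsity and asymptotically minimax.
\emph{Ann. Statist.} \textbf{44}, 1038--1068.

\bibitem[Vorontsov and Shestakov(2023)]{VS}
Vorontsov, M.~O. and Shestakov, O.~V. (2023). Mean-square risk of the FDR procedure under weak
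dependence. \emph{Inform. Primen.} \textbf{17}(2), 34--40.

\bibitem[Wu and Zhou(2013)]{WZ}
Wu, Z. and Zhou, H.~H. (2013). Model selection and sharp asymptotic minimaxity.
\emph{Probab. Theory Related Fields} \textbf{156}, 165--191.

\bibitem[Zhang(2012)]{Zhang}
Zhang, C.-H. (2012). Minimax $\ell_q$ risk in $\ell_p$ balls. \emph{IMS Collections} \textbf{8},
78--89.

\end{thebibliography}
\end{document}
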